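\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amsthm,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tor}{Tor}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Optimal Homologous Chains, Inherited Torsion,\\ and Strictly Modular Integer Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dey, Hirani and Krishnamoorthy showed that a lightest integer chain homologous to a given one can be found in polynomial time in a complex without relative torsion. We allow torsion of any fixed order (Theorem~\ref{thm:main}):
\begin{quote}\emph{Fix $m$. The optimal homologous $p$-chain problem is solvable in deterministic polynomial time on the complexes $K$ for which the torsion subgroup of $H_p(K)$ has order at most $m$ and maps onto that of $H_p(K,L_0)$ for every pure $p$-dimensional subcomplex $L_0$.}\end{quote}
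These complexes can be recognized in polynomial time, and the problem is NP-hard if either condition is dropped. We obtain the theorem by solving totally unimodular integer programs with an additional constraint in an arbitrary fixed finite abelian group. This proves the conjecture that strictly $\Delta$-modular integer programs are solvable in polynomial time for every fixed $\Delta$, which was known for $\Delta\le2$. We also show that submodular functions can be minimized in polynomial time under a congruence constraint of any fixed modulus.
\end{abstract}

\section{Introduction}

Let $K$ be a finite simplicial complex with weights on its $p$-simplices. The optimal homologous chain problem (OHCP) asks for an integer chain of least weighted $1$-norm that is homologous to a given one. Dey, Hirani and Krishnamoorthy~\cite{DHK} proved that $[\partial_{p+1}]$ is totally unimodular exactly when $H_p(L,L_0)$ is torsion-free for all pure subcomplexes $L_0\subset L$ of dimensions $p$ and $p+1$. In that case a linear program solves OHCP.

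Dunfield and Hirani~\cite{DH} then showed that OHCP is NP-hard in general. Krishnamoorthy and Smith~\cite{KS} found a weaker condition under which the linear program has an integral optimum. Once $H_p(K)$ has torsion, however, that program gives wrong answers, because it assigns weight zero to every torsion class. Morell, Seidel and Weltge~\cite{MSW} overcame this for circulations on non-orientable surfaces of fixed genus.

We say that $K$ has \emph{inherited torsion} if all the torsion of each $H_p(K,L_0)$ comes from the torsion of $H_p(K)$. This includes the complexes of~\cite{DHK}. For $p=1$ it also includes every complex with finite $H_1$, such as a triangulated projective plane or lens space. We show that inherited torsion of order $m$ means that the boundaries form a subgroup of index $m$ in the integer kernel of a totally unimodular matrix. Most of the paper is an algorithm for optimizing over the cosets of such subgroups.

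That problem is equivalent to \emph{strictly $m$-modular} integer programming, in which the constraint matrix has full column rank and all maximal minors in $\{0,\pm m\}$. Its polynomial solvability is stated as a conjecture in~\cite{NNSZ}. Artmann, Weismantel and Zenklusen~\cite{AWZ} settled $m=2$. For $m=3,4$ there are randomized algorithms for feasibility only~\cite{NSaZ,NNSZ}. For $m>2$, optimization was known for network matrices, with randomization and unary costs, and for their transposes with a prime power modulus~\cite{NSaZ,NSuZ}. The possibility that other moduli make submodular minimization hard was raised in~\cite{BGG}. Our algorithm is deterministic and accepts every totally unimodular matrix, every fixed group, and costs in binary.

Like~\cite{AWZ,NSaZ,NNSZ}, we use Seymour's decomposition, whose main pieces consist of the tensions or the flows of a digraph. For each piece we compute a short list of candidates \emph{without looking at the group constraint}. Dynamic programming then joins the pieces. For tensions, it suffices to guess boundedly many potentials. For flows, it suffices to guess boundedly many shortest paths.

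\section{Background}

\subsection{Homology and finite groups}
Chains have integer coefficients. We write $C_p$, $Z_p$ and $B_p$ for the chains, cycles and boundaries of $K$, and $\Tor$ for the torsion subgroup. A pure $p$-dimensional subcomplex is a set of $p$-simplices, possibly empty, together with their faces.

Throughout, $G$ is an abelian group of order $m$, its elements are called \emph{labels}, and \emph{bounded} means bounded in terms of $m$. The \emph{zero-sum principle} says that any $m$ labels have a nonempty subfamily with sum zero. It follows by comparing partial sums.

\subsection{Regular lattices}
A lattice $\Lambda\subseteq\Z^E$ is \emph{regular} if it is the integer kernel of a totally unimodular matrix. A sum is \emph{conformal} if no two summands have opposite signs in a coordinate. We use the following facts of Tutte and Camion (see~\cite{Oxley,Schrijver}). A lattice is regular if and only if each of its vectors is a conformal sum of $\{0,\pm1\}$-vectors of the lattice. These can be chosen to be \emph{circuits}, that is, to have minimal support. The circuits define a regular matroid, whose cycle space is $\Lambda$ modulo $2$. This matroid determines $\Lambda$ up to sign changes of coordinates, which can be found in polynomial time.

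A \emph{joint} of $\Lambda$ is a set $Z$ of coordinates of one of two kinds: a single coordinate that supports no circuit, or a \emph{triangle}, which is a triple such that $\one_Z$ is a circuit. Write the vectors of $\Lambda$ as $(x,z)$ with $z\in\Z^Z$. The \emph{pattern} of $x$ is $z$, taken modulo $\one_Z$ for a triangle. It is determined by $x$. The patterns $\pm e_j$ are \emph{units}. Choosing $z$ to have median zero in the triangle case, we write it as a sum of $|z|=\sum|z_j|$ units, the \emph{units of $z$}. A \emph{state} is a $0/1$-vector $x$ that has a pattern. Given a linear cost $w$, let $f(z)$ be the least cost of a state with pattern $z$, or $\infty$ if there is none. It can be computed by linear programming.

\begin{lemma}\label{lem:steps}
\emph{(a)} A vector with pattern $z$ is a conformal sum of nonzero $\{0,\pm1\}$-vectors, called steps, whose nonzero patterns are exactly the units of $z$.

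\emph{(b)} Let $x,x+g_1,\dots,x+g_k$ be states. Suppose that the $g_i$ have unit patterns whose sum is zero or a unit. Then $\sum g_i=g+\sum u_j$, where $x+g$ and all $x+u_j$ are states and the $u_j$ have pattern zero.

\emph{(c)} The function $f$ is convex on $\Z$, or submodular on $\Z^3$, respectively.
\end{lemma}
\begin{proof}
(a) Decompose $(x,z)$ conformally into circuits. We must exclude a circuit $g$ that equals $(1,0,-1)$ on a triangle. The vectors supported on $\operatorname{supp}g\cup Z$ are spanned by $g$ and $\one_Z$. So $g+\one_Z$ would have minimal support and entries $1$ and $2$, which is impossible.

(b) If $k\ge2$, two of the patterns add up to zero or a unit, since otherwise the total has size $k$. Let these be the patterns $\alpha,\beta$ of $g_1,g_2$. Then $\alpha$ is a unit of $\alpha-\beta$. Take a step $q$ of $g_1-g_2$ with pattern $\alpha$, replace $g_1,g_2$ by $g_1-q,g_2+q$, and use induction.

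(c) The units of $(z\vee z')-z$ are among those of $z'-z$. Take cheapest states for $z$ and $z'$, and transfer the corresponding steps of their difference from one to the other. This gives states for $z\vee z'$ and $z\wedge z'$ with the same total cost. For convexity, transfer one step.
\end{proof}

\subsection{Paths and walls}
Paths, walks and cycles in digraphs are directed, and disjoint means vertex-disjoint. A vertex set is \emph{well-linked} if for any subsets $A,B$ of equal size there are $|A|$ disjoint paths from $A$ to $B$. A \emph{wall} of order $h$ consists of $h$ disjoint concentric cycles, the \emph{rings}, all oriented alike, and $2h$ disjoint \emph{radial paths}, directed alternately inwards and outwards. Each ring meets each radial path in a path, whose ends are \emph{nails}.

\begin{theorem}[Kawarabayashi and Kreutzer~\cite{KK}, as stated in {\cite[Section 2]{KKKX}}]\label{thm:grid}
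For every $h$ there is $n$ such that a digraph with a well-linked set $T$ of size $n$ contains a wall of order $h$ with the following property. Any $h$ nails are joined to $T$ by $h$ disjoint paths, and from $T$ by $h$ disjoint paths.
\end{theorem}

\begin{lemma}\label{lem:paths}
Let a digraph have arc costs $w\ge0$, and let $\eta>0$. Suppose that for all vertex weights $\ell\ge0$ of total at most $t$, some walk $P$ from $A$ to $B$ has $w(P)/\eta+\ell(P)<1$. Then there are $t$ disjoint paths from $A$ to $B$, each of cost at most $\eta$.
\end{lemma}
\begin{proof}
Maximizing $\sum_P(1-w(P)/\eta)$ over families of disjoint paths from $A$ to $B$ is a minimum cost flow problem. By integrality and duality its value exceeds $t$. The terms of an optimal family lie in $[0,1]$.
\end{proof}

\section{Problem formulation}

Section~\ref{sec:complexes} reduces OHCP to the following result.

\begin{theorem}\label{thm:coset}
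Fix $m$. Given a regular lattice $\Lambda$, a subgroup $\Lambda'$ of index $m$, and integer vectors $a,w$, one can solve $\min\{w\cdot x: x\in a+\Lambda',\ x\ge0\}$ in deterministic polynomial time.
\end{theorem}

\subsection{Reduction to binary variables}
Put $G=\Lambda/\Lambda'$. As $\Lambda$ is a direct summand of $\Z^E$, the quotient map extends to a homomorphism $\gamma:\Z^E\to G$. We call $\gamma(x)$ the label of $x$. If the linear relaxation is unbounded, the problem is unbounded or infeasible, and solving it with $w=0$ decides which. So let $x^0$ be an integral optimum of the relaxation.

As in~\cite{NSaZ}, some optimum $x$ has $\|x-x^0\|_\infty<m$, if there is a solution at all. Indeed, the circuits in a conformal decomposition of $x-x^0$ have nonnegative cost, and zero-sum subfamilies can be dropped. Replace each column $e$ of the matrix defining $\Lambda$ by $m$ copies of it and $\min(m,x^0_e)$ copies of its negative. The problem takes the form
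\begin{equation}\label{eq:01}
\min\{w\cdot x: x\in\Lambda\cap\{0,1\}^E,\ \gamma(x)=r\}.
\end{equation}
Number the coordinates and replace $w_e$ by $7^{|E|+1}w_e+7^e$. Now $w$ is \emph{generic}: no nonzero vector with entries in $\{-3,\dots,3\}$ has cost zero. After complementing some coordinates, $0$ is the cheapest $0/1$-vector of $\Lambda$. Let $x^*$ be the optimum of~\eqref{eq:01}.

\subsection{Reduction to one piece}
We use Seymour's theorem~\cite{Seymour} in the form given by Dinitz and Kortsarz~\cite{DK}. For a regular matroid one can compute in polynomial time a tree of \emph{pieces}. Each piece is graphic, cographic, or obtained from the ten-element matroid $R_{10}$ by deletions and parallel extensions. Nonadjacent pieces are disjoint. Adjacent pieces share nothing, one non-loop element, or a common three-element circuit. The cycles of the matroid are the symmetric differences of cycles of the pieces that agree on the shared elements.

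By splitting off loops and parallel classes, we may assume that the graphic pieces have no loops and that the pieces of the third kind have at most ten elements. Following Aprile and Fiorini~\cite{AF}, we may also assume that each shared triple $Z$ of a cographic piece is the star of a vertex of degree three. To see this, let $A,B$ be the sides of the bond $Z$ in the graph $\Gamma$. If another shared triple has edges on both sides, one of its edges is alone on its side. This edge is a bridge of that side, so it is in series with an edge of $Z$ and can be moved across without changing the matroid. After these moves, replace the piece by those of $\Gamma/A$ and $\Gamma/B$, both attached to a graphic triangle with tripled edges. This lowers the number of shared triples that are not stars.

Orient the pieces so that each shared triple is a triangle. The lattice of a graphic piece consists of the circulations of a digraph, and we call it a \emph{flow piece}. That of a cographic piece consists of the potential differences of a digraph, and we call it a \emph{tension piece}. Glue two lattices along a joint by taking the pairs of vectors with equal patterns. Pairing up steps shows that the result is regular, and the other joints remain joints. Its cycle space is the one described above, since after adding $Z$ a cycle meets $Z$ at most once and the signs can be matched. Hence, after sign changes, the pieces glue to $\Lambda$.

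The pattern $z$ of $x^*$ at any joint has $|z|<m$. Otherwise, pairing steps on the two sides gives $m$ disjoint nonzero vectors of $\Lambda$ below $x^*$. Each has positive cost, and the zero-sum principle contradicts optimality.

Root the tree. Consider one piece, and fix a pattern $z_0$ with $|z_0|<m$ at the joint with its parent, if there is one. The \emph{gadgets} of the piece are its child subtrees and its unshared coordinates. A coordinate has the states $0,1$, equal to their patterns. Let $f_i$ be the function $f$ of gadget $i$. A \emph{profile} is a list of patterns, one for each gadget. A \emph{configuration} is a list of states whose profile, together with $z_0$, comes from a vector of the piece. It is \emph{extremal} if it is the cheapest configuration with its label and all its patterns have size less than $m$.

\begin{proposition}\label{prop:list}
One can compute in polynomial time a list of profiles that contains the profile of every extremal configuration.
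\end{proposition}

A child that shares nothing with the piece has only the zero pattern and can be ignored here. The proposition is trivial for pieces with at most ten elements. Sections~\ref{sec:tension} and~\ref{sec:flow} prove it for the others.

\begin{proof}[Proof of Theorem~\ref{thm:coset}]
Working upwards, store for each subtree, each $z_0$ and each label the cheapest state found. For each listed profile, dynamic programming over $G$ gives the cheapest combination of stored gadget states with each total label. The restriction of $x^*$ to any subtree is extremal, so by induction it is stored. At the root we obtain $x^*$.
\end{proof}

\section{Tension pieces}\label{sec:tension}

\subsection{Submodular functions}
Let $f$ be submodular on a family of subsets of $V$ that contains $V$ and is closed under union and intersection. Assume $f(V)=0$, and put $\delta(T)=-\min_{S\supseteq T}f(S)\ge0$. Let $\gamma:V\to G$ be extended additively to sets.

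\begin{theorem}\label{thm:sub}
If $f(S)\ge0$ whenever $\gamma(S)=\gamma(V)$, then $\delta(T)=0$ for some $T$ of bounded size.
\end{theorem}

For cyclic groups of prime power order this is essentially the result of~\cite{NSuZ}. We begin with some preparation.

Call $S$ \emph{closed} if no superset has a smaller value. Then $f(Y\cap S)\le f(Y)$ for all $Y$. So intersections of closed sets are closed, and the least closed superset $\overline T$ of $T$ has value $-\delta(T)$. For closed sets $S_1,\dots,S_k\supseteq B$, submodularity gives
\begin{equation}\label{eq:union}
f(S_1\cup\dots\cup S_k)\le\textstyle\sum_i f(S_i)+(k-1)\delta(B).
\end{equation}
Given $B$, group the points $v\notin\overline B$ into \emph{classes} according to the set $\overline{B+v}$, and order the classes by inclusion of these sets. An \emph{ideal} is the union of $\overline B$ and a down-set of classes. Every closed superset of $B$ is an ideal. An ideal with $k\ge1$ maximal classes is a union of $k$ sets $\overline{B+v}$. If such an ideal has $f\ge0$, then~\eqref{eq:union} gives a point $v$ with
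\begin{equation}\label{eq:decay}
\delta(B+v)\le(1-1/k)\,\delta(B).
\end{equation}
By the zero-sum principle, an ideal that is minimal with a given label has fewer than $m$ maximal classes, as observed in~\cite{NNSZ}.

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
We use induction on $m$, the case $m=1$ being trivial. We may assume that $\delta$ is positive on all sets of size at most $2m^2$. Start from such a set with least $\delta$, and apply~\eqref{eq:decay} repeatedly to minimal ideals of label $\gamma(V)$. We get a set $B$ of bounded size with
\begin{equation}\label{eq:deep}
9m^4\,\delta(B)<\delta(T)\qquad\text{whenever }|T|\le2m^2.
\end{equation}

\emph{An antichain.} We choose classes in rounds. Let $H$ be generated by the labels of the classes chosen so far, and suppose $H\ne G$. Consider the maximal classes among those that have label outside $H$ and lie below no chosen class. Suppose there are fewer than $2m^3$. The ideals containing them and the chosen classes can omit only classes with labels in $H$. Induction, applied to these ideals and the group $H$, then finishes the proof. Otherwise choose $2m^2$ of these maximal classes with a common label. By maximality the chosen classes remain an antichain, and $H$ grows.

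So we may assume that there is an antichain $P_1,\dots,P_s$, with $s\le2m^2$, in which each maximal subgroup $H$ has $2m$ classes of its own with labels outside $H$. Write $H_i$ for the subgroup that owns $P_i$.

Let $J_i$ be the least ideal containing $P_i$. Put $J=\bigcup J_i$ and $J_i^\circ=J_i\setminus\bigcup_{j\ne i}J_j$. Take a minimal ideal $J_i'\subseteq J_i\setminus P_i$ for which $Q_i=J_i^\circ\setminus J_i'$ has label $\gamma(P_i)$. It has fewer than $m$ maximal classes. The sets $Q_i$ are disjoint. Both $J$ and $J\setminus Q_i=J_i'\cup\bigcup_{j\ne i}J_j$ are unions of at most $3m^2$ closed supersets of $B$. The function $g=f+\delta(B)$ is nonnegative on supersets of $B$, and~\eqref{eq:union} gives
\[
g(J),\ g(J\setminus Q_i)\le\tau:=3m^2\delta(B).
\]

\emph{One point in each $Q_i$.} Let $\mathcal I_i$ consist of the sets of the family between $J\setminus Q_i$ and $J$. We claim that some $v_i\in Q_i$ has the following property. Every $S\in\mathcal I_i$ containing $v_i$ has a subset $S'\in\mathcal I_i$ with
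\begin{equation}\label{eq:track}
\gamma(S'\cap Q_i)\notin H_i,\qquad g(S')\le2g(S).
\end{equation}
The members of $\mathcal I_i$ with $g\le\epsilon$ cut $Q_i$ into cells, which get finer as $\epsilon$ grows. A cell with label outside $H_i$ always has a subcell with label outside $H_i$. So we can choose $v_i$ whose cell has label outside $H_i$ for every $\epsilon$.

If two sets have $g\le\epsilon$, so does their union or their intersection. Hence the integer span of their indicator functions on $Q_i$, together with the constants, is a ring. It therefore contains the indicator of every cell. Take $\epsilon=g(S)$, express the cell of $v_i$ in this span, and multiply by the indicator of $S$. We find that $S'=S\cap S''$ has $\gamma(S'\cap Q_i)\notin H_i$ for some $S''\in\mathcal I_i$ with $g(S'')\le\epsilon$. Submodularity gives $g(S')\le2\epsilon$, proving the claim.

\emph{Correcting the label.} Let $T=\{v_1,\dots,v_s\}$ and $Y=\overline T\cap J$. Then $f(Y)\le-\delta(T)+\tau$. Put $S_i=Y\cup(J\setminus Q_i)$, and take $S_i'$ as in~\eqref{eq:track}. For each maximal subgroup, call \emph{cheap} the $m$ of its $2m$ indices that have the smallest $g(S_i)$. For a set $I$ of cheap indices, let $S_i^*=S_i'$ if $i\in I$, and $S_i^*=J\setminus Q_i$ otherwise. Intersect $Y$ with these sets one at a time. At step $i$ the union of the two sets is $S_i$, so
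\[
f\Big(Y\cap\bigcap_iS_i^*\Big)\le f(Y)+\sum_i\big(g(S_i^*)-g(S_i)\big)
\le f(Y)+s\tau+\sum_{i\in I}g(S_i)-\sum_{i\notin I}g(S_i).
\]
This is at most $-\delta(T)+(s+1)\tau$, which is negative by~\eqref{eq:deep}.

The label of this set is a constant plus $\sum_{i\in I}\gamma(S_i'\cap Q_i)$. These subsums cover $G$. Indeed, admit the cheap indices one at a time. While the set of subsums is proper, its stabilizer lies in a maximal subgroup, and an unused index of that subgroup enlarges it. Fewer than $m$ indices are needed. So some set of label $\gamma(V)$ has negative value, a contradiction.
\end{proof}

\begin{corollary}
For every fixed finite abelian group, an integer-valued submodular function can be minimized over the sets with a given label in polynomial time.
\end{corollary}
\begin{proof}
Break ties by a small modular perturbation, and let $S^*$ be optimal. Apply Theorem~\ref{thm:sub} to the subsets of $S^*$ and to the complements of its supersets. We get bounded sets $T\subseteq S^*$ and $T'\subseteq V\setminus S^*$ such that $f(S)\ge f(S\cap S^*)+f(S\cup S^*)-f(S^*)\ge f(S^*)$ whenever $T\subseteq S\subseteq V\setminus T'$. As in~\cite{NSuZ}, try all $T,T'$ and minimize without the constraint.
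\end{proof}

\subsection{The list for a tension piece}
Let $V$ be the set of vertices other than the centres of triangles. The \emph{terminals} of a gadget are the ends of its edge, or the three neighbours of its centre. Up to a fixed sign, its pattern is the potential on its terminals modulo constants.

Let $X$ be extremal, with potential $y\in\{0,\dots,m|V|\}^V$. A \emph{loop} is a nonzero change in the state of one gadget that preserves its pattern. We will \emph{pin} some vertices and gadgets, and pinning a gadget pins its terminals. A \emph{move along $C$}, where $C$ contains no pinned vertex, is a change of $X$ to a configuration with potential $y+\one_C$ that leaves the pinned gadgets alone. First pin the terminals of the parent joint and the gadgets that have a loop of negative cost. By the zero-sum principle there are fewer than $m$ such gadgets. All remaining loops have positive cost.

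\begin{lemma}\label{lem:pin}
Let $\epsilon\ge0$. If every move of label zero costs at least $-\epsilon$, then after boundedly many further pinnings every move costs at least $-\epsilon$.
\end{lemma}
\begin{proof}
Let $h(C)$ be the least cost of a move along $C$, plus $\epsilon$ if $C\ne\emptyset$. By Lemma~\ref{lem:steps}(c), this is a submodular function of the complement of $C$. Let $\delta=-\min h$, for the current pinning.

We use induction on $m$, the case $m=1$ being trivial. Let $\theta$ be least such that some $a\ne0$ is the label of a loop of cost at most $\theta$ in each of $m$ gadgets, with $\theta=\infty$ if there is no such $a$. Pin these gadgets, and also the fewer than $m^2$ gadgets that have a loop of nonzero label and cost below $\theta$.

We first arrange that $\delta<\theta$. Suppose $\theta<\infty$. A move with label in $\langle a\rangle$ costs at least $-\epsilon-m\theta$, since those $m$ loops can cancel its label. Induction for $G/\langle a\rangle$ gives $\delta\le m\theta$. Now the label of the cheapest move along $C$ is a polynomial of degree at most three in $\one_C$. A minimal ideal on whose complement it vanishes has boundedly many maximal classes. For otherwise Ramsey's theorem gives $6m$ of these classes on which the coefficients depend only on the degree. Removing them preserves the label, as $m$ divides $\binom{6m}{j}$ for $j=1,2,3$. So~\eqref{eq:decay} applies with bounded $k$, and boundedly many pinnings give $\delta<\theta$.

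Next we make the label linear. In each unpinned gadget, let $g_j^\pm$ be the cheapest change of state with pattern $\pm e_j$, and let the bit $z_j$ say whether terminal $j$ lies in $C$. Introduce bits $o$ and $s_j\ge\max(z_j,o)$, and form the vector
\[
\textstyle\sum_j\big((s_j-o)\,g_j^++(s_j-z_j)\,g_j^-\big),
\]
which has pattern $z$. If some $g_j^\pm$ does not exist, require its coefficient to vanish. The allowed assignments of all the bits are closed under maximum and minimum. Let $h'$ be the total cost of these vectors, plus $\epsilon$ if $C\ne\emptyset$. Then $h'$ is submodular, and the total label is linear in the bits. Taking $o$ to be a majority value of the $z_j$, and $s_j=\max(z_j,o)$, gives $h'=h(C)$.

By Lemma~\ref{lem:steps}(b), the vectors of an assignment add up to a move plus loops. If $h'<0$, each of these loops costs less than $\delta<\theta$ and so has label zero. The move costs less than $-\epsilon$, so the assignment has nonzero label. Theorem~\ref{thm:sub}, applied to complements, gives boundedly many bits whose vanishing forces $h'\ge0$. Pin the corresponding vertices and gadgets.
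\end{proof}

Apply the lemma with $\epsilon=0$, and also with $-\one_C$ in place of $\one_C$. We get a bounded set $T$ such that $F=\sum f_i$ satisfies $F(y\pm\one_C)\ge F(y)$ whenever $C\cap T=\emptyset$. The function $F$ is submodular and invariant under adding constants. For such functions this local condition implies that $y$ minimizes $F$ among the potentials that agree with it on $T$~\cite[Theorem 7.14]{Murota}.

So try all $T$ and all values on $T$. Prescribing these values amounts to prescribing the tensions of new edges within $T$. The glued lattice stays regular, so a linear program finds the cheapest configuration, which is unique by genericity. The profiles so found form the list required in Proposition~\ref{prop:list}.

\section{Flow pieces}\label{sec:flow}

Now the \emph{terminals} of a gadget are the vertices of its edge or triangle, and a unit is an arc between two terminals. The units of a pattern have a common head or a common tail. Any two arcs of a gadget have a common end. We regard a profile as a multiset of arcs, and all configurations have the same boundary.

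The \emph{residual digraph} of a profile $(z_i)$ has an arc of cost $f_i(z_i+u)-f_i(z_i)$ for each gadget $i$ and each unit $u$ for which this is finite. Two arcs of one gadget on a path or cycle are consecutive. By Lemma~\ref{lem:steps}(b), they can be merged or cancelled without increasing the cost.

We first study labelled digraphs. We then show that the negative residual cycles of an extremal configuration have a bounded fractional cover, and finally use this cover to build the list.

\subsection{Digraphs that miss a label}
Let the arcs of a digraph $U$ have labels in an abelian group of order at most $m$. Say that $U$ \emph{misses} $r$ if no family of disjoint cycles, the empty family included, has total label $r$. For a complex character $\chi$ and a walk $P$, write $\chi(P)$ for the value of $\chi$ on the label of $P$.

A \emph{hub} is a subgraph $F$ with zero labels, together with disjoint vertex sets $I,O$, such that any $A\subseteq I$ is joined to any $B\subseteq O$ of the same size by $|A|$ disjoint paths in $F$. An \emph{ear} is a walk from $O$ to $I$ with no inner vertex in $F$.

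\begin{lemma}\label{lem:hub}
If $U$ misses $r$, then for each hub there are a character $\chi$ with $\chi(r)\ne1$ and a set of at most $2m^2$ vertices that meets every ear $P$ with $\chi(P)\ne1$.
\end{lemma}
\begin{proof}
Keep only the arcs that lie on ears. Give arc $e$ the weight $\chi(e)x_e$, where the $x_e$ are indeterminates, and let $A_\chi$ be the weighted adjacency matrix. Let $M_\chi$ be the $O\times I$ block of $(1-A_\chi)^{-1}$. It is the generating function of the ears, so $M_\chi=M_1$ if and only if $\chi=1$ on all ears.

Suppose that $M_1-M_\chi$ has rank $\rho$ over $\mathbb C(x)$. We claim that $2\rho$ vertices meet all ears with $\chi\ne1$. Let $\alpha_v^\chi$ be the $O\times\{v\}$ block of $(1-A_\chi)^{-1}$, regarded as a linear form on the left kernel of $M_1-M_\chi$. Let $\beta_v^\chi$ be the $\{v\}\times I$ block, regarded as a form on the right kernel. Define $\alpha^1_v,\beta^1_v$ on the same kernels. Each partial derivative of $M_1-M_\chi$ vanishes between the two kernels. So for each arc $e=uv$,
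\begin{equation}\label{eq:tensor}
\alpha_u^1\otimes\beta_v^1=\chi(e)\,\alpha_u^\chi\otimes\beta_v^\chi,\qquad
\alpha_u^1\otimes\beta_u^1=\alpha_u^\chi\otimes\beta_u^\chi .
\end{equation}
The second identity is the sum of the first over the arcs leaving $u$, with weights $x_e$.

The columns with $\alpha_v^1=0$ span at most $\rho$ dimensions. There cannot be $\rho+1$ disjoint paths from $O$ to such vertices, since setting $x_e=1$ on the paths and $x_e=0$ elsewhere would give a nonzero minor. By Menger's theorem, $\rho$ vertices meet all paths from $O$ to such vertices. Likewise $\rho$ vertices meet all paths to $I$ from vertices with $\beta_v^1=0$. Along an ear that avoids both sets, \eqref{eq:tensor} gives $\beta_v^\chi=b_v\beta_v^1$ with $b_u=\chi(e)b_v$. At both ends $b=1$, because $\alpha^\chi=\alpha^1$ on $O$ and $\beta^\chi=\beta^1$ on $I$. So $\chi=1$ on the ear, as claimed.

While some $M_1-M_\chi$ has rank strictly between $0$ and $m$, delete the arcs at the vertices given by the claim. This uses at most $2m^2$ vertices in all. At the end each difference is zero or has rank at least $m$.

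Add all arcs from $I$ to $O$, with label zero and with a matrix $N$ of new indeterminates as weights. By the definition of a hub, this digraph still misses $r$. The signed generating function of its families of disjoint cycles is $d_\chi\det(1-M_\chi N)$, where $d_\chi=\det(1-A_\chi)$. Hence $\sum_\chi\overline{\chi(r)}\,d_\chi\det(1-M_\chi N)=0$. Substituting $N=N'(1+M_1N')^{-1}$ gives the polynomial identity in $N'$
\[
\sum_\chi\overline{\chi(r)}\,d_\chi\det\big(1+N'(M_1-M_\chi)\big)=0 .
\]
For the $\chi$ with $M_\chi\ne M_1$, choose vectors $v_\chi$ such that the vectors $(M_1-M_\chi)v_\chi$ are independent. Let $N'$ map these to $-v_\chi$. Their terms vanish. Setting $x=0$ in what remains, we find that $\overline{\chi(r)}$ sums to zero over the $\chi$ with $M_\chi=M_1$. So one of these has $\chi(r)\ne1$.
\end{proof}

To \emph{regauge} is to add $\varphi(v)-\varphi(u)$ to the label of each arc $uv$, for some function $\varphi$ on the vertices. This preserves the labels of closed walks.

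\begin{lemma}\label{lem:wall}
Let $k>2m^2$ and $b=3m(4m^2+1)$. After regauging, every wall $W$ of large enough order $h(k,m)$ contains hubs $F_1,\dots,F_b$, each with at least $k$ nails, with the following property. If $U\supseteq W$ misses $r$, then for some $i$ and some $\chi$ with $\chi(r)\ne1$, a set of at most $6m^2$ vertices meets every walk $P$ from $F_i$ to $F_i$ with $\chi(P)\ne1$.
\end{lemma}
\begin{proof}
Take consecutive radial paths $P_0,\dots,P_{4k+1}$, and regauge so that their labels vanish. They cut each ring into $4k+2$ segments. Choose $bk$ rings with the same list of segment labels, and let $W'$ be the union of these rings and radial paths. Regauge again so that all labels in $W'$ vanish, except for one arc of each ring between $P_{4k+1}$ and $P_0$. These arcs have a common label $g$.

Split the chosen rings into $b$ consecutive groups of $k$. A group, with the parts of the radial paths between its rings, is a \emph{band}. The bands are disjoint and strongly connected. Let $F_i$ be the part of band $i$ between $P_0$ and $P_{2k+1}$, with $I$ and $O$ the first and last vertices of its $k$ ring portions. This is a hub by Menger's theorem. Indeed, a set of fewer than $|A|$ vertices misses a ring through $A$, a ring through $B$, and one of $P_1,\dots,P_{2k}$ in each direction.

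Lemma~\ref{lem:hub} gives a character and a set $Z_i$ for each $F_i$. Each $Z_i$ meets at most $2m^2$ bands. By the choice of $b$, we find three hubs, say $F_1,F_2,F_3$, with the same character $\chi$ and such that each $Z_i$ misses the other two bands. Some ring of band $1$ misses $Z_1$ and contains an ear of label $g$. So $\chi=1$ on all arcs of $W'$.

Suppose that a walk from $F_1$ to $F_1$ avoids $Z_1\cup Z_2\cup Z_3$ and has $\chi\ne1$. Cut it at its visits to the three hubs. Some part $P$ has $\chi(P)\ne1$, and it misses one of the three, say $F_i$. The set $Z_i$ misses a ring of band $i$, the other two bands, and one of $P_{2k+2},\dots,P_{4k+1}$ in each direction. Within these we extend $P$ to an ear of $F_i$ that avoids $Z_i$ and has $\chi\ne1$. This is a contradiction.
\end{proof}

\subsection{Covering the negative cycles}

\begin{proposition}\label{prop:cover}
There is a constant $\kappa=\kappa(m)$ with the following property. For every extremal $X$, the gadgets can be given lengths $\ell_i\ge0$ of total at most $\kappa$ so that every nonempty closed walk of nonpositive cost in the residual digraph of $X$ has length at least $1$. Here an arc has the length of its gadget.
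\end{proposition}

The use of a wall and a covering digraph below is close to~\cite{KKKX}. Step 3 is a form of the region growing argument of~\cite{Seymour2}.

\begin{proof}
By genericity, no residual cycle has cost zero. So it suffices to treat the \emph{improving} cycles, which have negative cost and use each gadget at most once. By duality we must bound the total weight of a \emph{packing}, that is, of weights $\Phi_C\ge0$ on improving cycles that load each gadget by at most $1$. Let $X^C$ be obtained from $X$ by giving each gadget of $C$ the cheapest state with its new pattern. It is cheaper than $X$.

\smallskip\noindent\emph{Step 1: induction.}
For a set $J$ of coordinates, let $N(J)$ be the set of labels $\gamma(Y)-\gamma(X)$, where $Y$ is a configuration that is cheaper than $X$ and agrees with $X$ outside $J$. Then $0\notin N(J)$. We find constants $\kappa_j$ such that a packing has weight less than $\kappa_j$ if all its $X^C$ agree with $X$ outside a set $J$ with $|N(J)|\le j$. We can take $\kappa_0=1$, and at the end $\kappa=\kappa_m$.

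Suppose that such a packing has weight at least $\kappa_j$, which is sufficiently large in terms of $m$ and $\kappa_{j-1}$. Call a family of its cycles \emph{large} if it has weight at least $\kappa_{j-1}$. By induction, the coordinates $J'$ changed by a large family have $N(J')=N(J)$. \emph{Any two large families use a common gadget.} Otherwise the nonempty set $N(J)$ would be closed under addition and would contain $0$.

Freeze the coordinates outside $J$. Complement coordinates so that the cheapest remaining configuration is $0$. Configurations are now circulations. By linear programming duality we can make $w\ge0$ without changing their costs. Scale so that $w(X)=1$, and put $r=\gamma(X)$. Then $-r\in N(J)$.

Call a state a \emph{link} if its pattern is a unit, and a \emph{loop} if its pattern is zero. Split the states of $X$ and of each $X^C$ into links and loops. By the zero-sum principle, the links of $X$ form fewer than $m$ cycles, and $X$ has nonzero loops in fewer than $m$ gadgets. So $X$ and $X^C$ have at most $m$ links in each gadget. Let $A_C^-$ and $A_C^+$ be their links in the gadgets of $C$. These two sets have the same boundary. Together they form a connected graph, whose vertex set $V(C)$ contains that of $C$. Let $w_C$ be the cost of $X$ in the gadgets of $C$. Then $X^C$ costs less than $w_C$ there, and $\sum\Phi_Cw_C\le1$.

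\smallskip\noindent\emph{Step 2: a digraph that misses $r$.}
Call a loop \emph{cheap} if it costs at most $1/(2m)$. Call a label \emph{popular} if at least $m$ gadgets have a cheap loop with that label, and let $H$ be generated by the popular labels. \emph{Exclude} $m$ such gadgets for each popular label, and all gadgets that have a cheap loop with an unpopular label. At most $m^2$ gadgets are excluded.

A \emph{port} is a pair consisting of a non-excluded gadget and one of its terminals. Let $\Pi$ be the digraph on the ports that has an arc for every link, and arcs of zero cost and label between all ports at the same terminal. Take its labels in $G/H$.

\emph{Every subgraph of $\Pi$ of total cost at most $1/(2m)$ misses $r$.} For consider a family of disjoint cycles in it with label $r$. In each gadget its links form one path or one cycle. By Lemma~\ref{lem:steps}(b) they add up to a state plus cheap loops. Dropping the loops gives a configuration with label in $r+H$. Fewer than $m$ cheap loops in distinct excluded gadgets correct the label to $r$. The total cost is at most $1/2$, contrary to the extremality of $X$.

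We will construct such a subgraph that violates Lemma~\ref{lem:wall}. Put $\sigma=1/20$, $t=6m^3+1$ and $k=13(t+m^2)/\sigma$. Take $b$ and $h\ge k$ from Lemma~\ref{lem:wall}, and $n$ from Theorem~\ref{thm:grid}. Put
\[
\eta'=\frac1{2m(bmt+1)},\qquad \eta=\frac{\sigma\eta'}{n^3+1}.
\]

\smallskip\noindent\emph{Step 3: distances.}
Let $\zeta\in\{\eta,\eta'\}$, and let the ports have weights $\ell\ge0$ of total at most $n+t$. Let $\ell_i$ be the total weight of the ports of gadget $i$, or $1$ if $i$ is excluded. Give a link $a$ of gadget $i$ the length $w(a)/\zeta+\ell_i$. Let $d$ be the resulting directed distance between terminals, truncated at $1$. A walk of length $\lambda<1$ lifts to $\Pi$, between any ports $p,q$ at its ends, with $w/\zeta+\ell\le\lambda+\ell(p)+\ell(q)$.

Let $A_X$ be the set of links of $X$. The circulation $\Psi=2A_X+\sum\Phi_C(A_C^+-A_C^-)$ dominates $\sum\Phi_C(A_C^++A_C^-)$. Its total length is at most $3/\zeta+3m\sum\ell_i$, which is bounded. For any set $A$ of terminals, the increase of $d(A,\cdot)$ along $\Psi$ is at most this length, and the decrease equals the increase. So $d(A,\cdot)$ varies by at most $\sigma$ on $V(C)$, except for cycles of total weight at most a constant $\beta=\beta(m)$.

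Call a set of terminals \emph{heavy} if it meets $V(C)$ for cycles of total weight at least $\beta+\kappa_{j-1}$. We claim:
\begin{quote}
$(*)$ If $d(A,\cdot)\le\rho$ on a heavy set, then $d(A,\cdot)\le\rho+2\sigma$ on $V(C)$, except for cycles of weight less than $\beta+\kappa_{j-1}$.
\end{quote}
Otherwise one large family has $d(A,\cdot)\le\rho+\sigma$ everywhere, and another has $d(A,\cdot)>\rho+\sigma$ everywhere. They share no vertex and hence no gadget, contrary to Step 1. The same statement holds for $d(\cdot,A)$. In particular, any heavy set is within distance $2\sigma$ of any other.

\smallskip\noindent\emph{Step 4: a cheap wall.}
Apart from bounded weight, each $C$ uses a non-excluded gadget that contains a link of $X$. Let $C$ mark a port of that link. Each port is marked by weight at most $1$. The marked ports are covered by boundedly many paths of $\Pi$ that follow $X$ and cost at most $\eta$ each. As $\kappa_j$ is large, one such path $Q$ has consecutive disjoint subpaths $Q_1^-,Q_1^+,\dots,Q_n^-,Q_n^+$, each marked by weight at least $\beta+\kappa_{j-1}+n/\sigma$. Let $Q_a$ be the subpath formed by $Q_a^-$ and $Q_a^+$.

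For port weights of total at most $n$, the terminals of the ports of $Q_a^\pm$ with $\ell\le\sigma$ form a heavy set. By Step 3, some walk from $Q_a^+$ to $Q_{a'}^-$ has $w/\eta+\ell\le4\sigma$. Lemma~\ref{lem:paths} gives $n$ disjoint such paths of cost at most $\eta$, for all $a,a'$. Let $U_0$ be the union of $Q$ and these paths. It costs at most $\sigma\eta'$.

The last vertices $v_a$ of the $Q_a^-$ form a well-linked set $T$ in $U_0$. Indeed, let $A,B\subseteq T$ have equal size. A set of fewer than $|A|$ vertices misses some $Q_a$ with $v_a\in A$, some $Q_{a'}$ with $v_{a'}\in B$, and one of the $n$ paths between them. Theorem~\ref{thm:grid} gives a wall in $U_0$. Regauge $\Pi$ and take hubs as in Lemma~\ref{lem:wall}.

\smallskip\noindent\emph{Step 5: walks with $\chi\ne1$.}
Fix a hub $F$, a character $\chi$ of $G/H$ with $\chi(r)\ne1$, and port weights of total at most $t$. Take $\zeta=\eta'$. Some $k$ nails of $F$ are joined to and from $T$ by disjoint paths. To each such nail $o$ belong four paths: one from $o$ to some $v_a$, one from some $v_{a'}$ to $o$, and $Q_a$ and $Q_{a'}$. Paths of the same kind are disjoint, so they contain at most three links of any gadget. By averaging, there is an $o$ for which $\ell(o)$ and the terms $\ell_i$ along its four paths add up to at most $13(t+m^2)/k=\sigma$. So $d(o,\cdot)\le3\sigma$ on $Q_a^+$, and $d(\cdot,o)\le3\sigma$ on $Q_{a'}^-$.

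By $(*)$, apart from bounded weight, each $C$ has both distances at most $5\sigma$ on $V(C)$. Apart from bounded weight, it also has $w_C\le\sigma\eta'/7$ and uses only gadgets with $\ell_i\le\sigma$. The cycles with all these properties form a large family. Since $-r\in N(J)$, some configuration $Y$ of label zero differs from $X$ only in coordinates changed by this family.

Consider a gadget used by the family. Let $\Sigma$ be the sum of the state of $X$ and the at most six other states that the $X^C$ of the family have there. The states of $X$ and $Y$ are at most $\Sigma$, and $w(\Sigma)\le\sigma\eta'$. So their loops have labels in $H$, and every link $a\le\Sigma$ has length at most $2\sigma$.

Both ends of $a$ are within $7\sigma$ of $o$, in both directions. This needs proof only for a third terminal that lies in no $V(C)$ of the family. There $\Sigma$ has zero boundary, so by Lemma~\ref{lem:steps}(a) the vector $\Sigma-a$ contains a link at that terminal in the opposite direction. The two links join it both ways to the other terminals.

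Suppose that $\chi=1$ on all closed walks through $o$ of length at most $16\sigma$. Let $\varphi(v)$ be the value of $\chi$ on a shortest walk from $o$ to $v$. Then each of these links $a=uv$ has $\chi(a)=\varphi(v)/\varphi(u)$. Since $X$ and $Y$ have the same boundary in these gadgets, $\chi(X)=\chi(Y)$, contrary to $\chi(r)\ne1$. So $\Pi$ has a closed walk through $o$ with $\chi\ne1$ and $w/\eta'+\ell\le17\sigma<1$.

Apply Lemma~\ref{lem:paths} to the covering digraph on $V(\Pi)\times G/H$, from $F\times\{0\}$ to $F\times\{g:\chi(g)\ne1\}$. Its hypothesis follows by projecting the vertex weights to $\Pi$. We obtain $t$ walks from $F$ to $F$ with $\chi\ne1$ and cost at most $\eta'$, such that each port lies on at most $m$ of them. No $6m^2$ ports meet them all. Add these walks to $U_0$, for all $F$ and $\chi$. The result costs at most $(bmt+1)\eta'=1/(2m)$. It misses $r$ by Step 2, and this contradicts Lemma~\ref{lem:wall}.
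\end{proof}

\subsection{The list for a flow piece}
Let $X$ be extremal, with lengths as in Proposition~\ref{prop:cover}. These lengths are used only in the analysis. Let $R_0$ be the cheapest configuration, found by linear programming. From now on $X$ and $R_0$ also denote their profiles. By the zero-sum principle, $X-R_0$ splits into fewer than $m$ cycles, so the patterns of $R_0$ have size less than $2m$. Redefine $f_i(z)=\infty$ for $|z|>2m$. Since $|z|$ is the largest absolute value of the boundary of $z$ at a terminal, adding a step of a difference and merging two arcs both respect this bound.

A potential $\pi$ is \emph{valid} for a profile $R$ if each residual arc $uv$ of $R$ has nonnegative reduced cost, that is, cost plus $\pi(u)-\pi(v)$. The profile $R_0$ has a valid potential $\pi_0$, as it has no negative residual cycle. By Lemma~\ref{lem:steps}(a), validity means that each pattern of $R$ minimizes the reduced cost in its gadget. Transferring one step between cheapest states shows:
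\begin{quote}
$(**)$ If $\pi$ is valid for $R$, the reverse of each arc of $X-R$ is a residual arc of $X$ of nonpositive reduced cost.
\end{quote}

We split any difference of profiles into \emph{trails} by a fixed rule. Order its arcs by gadget, and in a fixed way within each gadget. At each vertex, let the $k$th entering arc be followed by the $k$th leaving arc. If $R$ has a valid potential, then $X-R$ has fewer than $m$ closed trails. Indeed, the steps of each closed trail have positive total cost, and a zero-sum subfamily could be removed from $X$. Also, $X-R$ has length at most $3m\kappa$.

Fix an integer $n>6m\kappa$. Call a nonempty subtrail \emph{light} if its length is at most $1/(4n)$. A \emph{tower} is a sequence $I_0,I_1,\dots$ of the following kind. Each $I_j$ is a light subtrail of $X-R_j$, from $s_j$ to $t_j$. For $j\ge1$, both $s_j$ and $t_j$ lie on $I_{j-1}$. Finally $R_{j+1}=R_j+P_j$, where $P_j$ is a cheapest residual path of $R_j$ from $s_j$ to $t_j$ that uses each gadget at most once, chosen by a fixed rule.

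The usual update of potentials applies. Let $d_j$ be the reduced distance in the residual digraph of $R_j$, and put
\[
\varphi_j=\min\big(d_j(s_j,\cdot),\,d_j(s_j,t_j)\big),\qquad\pi_{j+1}=\pi_j+\varphi_j.
\]
Then $\pi_{j+1}$ is valid for $R_j$. The arcs of $P_j$ have reduced cost zero, so it is also valid for $R_{j+1}$.

\begin{lemma}\label{lem:tower}
Every tower has fewer than $n$ members.
\end{lemma}
\begin{proof}
We claim that for $i\le j$ there are residual walks of $X$ from $t_i$ to $t_j$ and from $s_j$ to $s_i$, of nonpositive $\pi_j$-reduced cost and length at most $(j-i)/(4n)$. Passing to $\pi_{j+1}$ does not raise their reduced costs, because $\varphi_j$ is largest at $t_j$ and smallest at $s_j$. By $(**)$ we can extend them backwards along $I_j$, to $t_{j+1}$ and from $s_{j+1}$. This proves the claim by induction.

Suppose that $I_{n-1}$ exists. Using it backwards too, we get a nonempty residual walk from each $t_i$ to each $s_{i'}$, of nonpositive $\pi_n$-reduced cost and length less than $1/2$. By Proposition~\ref{prop:cover}, $t_i\ne s_{i'}$. Hence $X-R_n$ has $n$ open trails, each from some $t_i$ to some $s_{i'}$. One of them has length less than $1/2$. By $(**)$, its reverse completes a closed walk of nonpositive cost and length less than $1$. This contradicts Proposition~\ref{prop:cover}.
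\end{proof}

A \emph{description} is a bounded list of polynomially bounded integers.

\begin{lemma}\label{lem:describe}
In any tower, $I_j$ can be computed in polynomial time from $R_j$ and a description.
\end{lemma}
\begin{proof}
We use downward induction on $j$, as Lemma~\ref{lem:tower} allows. The description names $s_j$ and $t_j$, which give $P_j$ and $R_{j+1}$. The difference $X-R_{j+1}$ has boundedly many trails and bounded length. Cut it into boundedly many parts, each light or a single arc.

In each light part that meets $I_j$, take the portion between its first and last visits to a vertex of $I_j$. If nonempty, this portion extends the tower, so it has a description by induction. Name individually the arcs of the part just before and after it, and also the remaining single-arc parts. We have now described a submultiset $D$ of $X-R_{j+1}$ that contains all arcs with an end on $I_j$.

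So $P_j+D$ differs from $X-R_j$ by arcs with no end on $I_j$. None of these lies in a gadget used by $I_j$, and none changes the boundary of a gadget at a vertex of $I_j$. By the rule for trails, $I_j$ is a subtrail of $P_j+D$. It remains to name its first and last arcs.
\end{proof}

Finally, $X-R_0$ splits into boundedly many light subtrails and single arcs. By Lemma~\ref{lem:describe}, the profile of $X$ has a description. Decode all descriptions, discarding those for which the computation fails. This proves Proposition~\ref{prop:list} and completes the proof of Theorem~\ref{thm:coset}.

\section{Simplicial complexes}\label{sec:complexes}

\subsection{Regularity and inherited torsion}
Let $\overline B=C_p\cap\R B_p$. Since $C_p/Z_p$ is free, $\Tor H_p(K)=\overline B/B_p$. The \emph{relaxation} of OHCP minimizes $\sum w_\sigma|x_\sigma|$ over $x\in c+\R B_p$, where $c$ is the input chain and $w\ge0$.

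\begin{theorem}\label{thm:char}
The following are equivalent, and can be tested in polynomial time.
\begin{enumerate}
\item[(a)] $\Tor H_p(K)\to\Tor H_p(K,L_0)$ is onto for every pure $p$-dimensional subcomplex $L_0$.
\item[(b)] The lattice $\overline B$ is regular.
\item[(c)] For all $c$ and $w$, the relaxation has an integral optimum $x$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $A$ be a matrix of the projection $C_p\to C_p/\overline B\cong\Z^n$, and let $S$ be the set of $p$-simplices of $L_0$. Then $\Tor H_p(K,L_0)=\Tor\big(C_p/(B_p+\Z^S)\big)$. Its quotient by the image of the finite group $\overline B/B_p$ is $\Tor(\Z^n/A\Z^S)$. So (a) says that every set of columns of $A$ generates a direct summand. Equivalently, every basis of columns has determinant $\pm1$. This holds exactly when $A$ is totally unimodular in a suitable basis of $\Z^n$, which is (b). It is tested using the Smith normal form and the recognition of total unimodularity~\cite{Schrijver}.

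Total unimodularity gives (c). Conversely, let $S$ be a basis of columns with $A\Z^S\ne\Z^n$. Choose $c$ with $Ac\notin A\Z^S$, and let $w$ be $0$ on $S$ and $1$ elsewhere. The unique optimum is supported on $S$ and is not integral.
\end{proof}

The chain in (c) is homologous to $c$ only up to torsion. Theorem~\ref{thm:coset} finds the best chain in the correct class.

\begin{theorem}\label{thm:main}
Fix $m$. On complexes that satisfy the conditions of Theorem~\ref{thm:char} and have $|\Tor H_p(K)|\le m$, OHCP is solvable in deterministic polynomial time. The weights may be any nonnegative rationals, and the weights and the input chain may be given in binary.
\end{theorem}
\begin{proof}
Write $x=x^+-x^-$ with $x^\pm\ge0$, and minimize $w\cdot(x^++x^-)$. The pairs with $x^+-x^-\in\overline B$ form a regular lattice, the kernel of $[A\ {-A}]$. Those with $x^+-x^-\in B_p$ form a subgroup of index at most $m$. Apply Theorem~\ref{thm:coset}.
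\end{proof}

If $[\partial_{p+1}]$ is totally unimodular, all the groups in (a) vanish. So the complexes of~\cite{DHK} fall within the case $m=1$.

\subsection{Special cases}
\begin{corollary}\label{cor:h1}
OHCP for $1$-chains is solvable in polynomial time on complexes whose first homology group is finite of bounded order. This covers all triangulations of any fixed compact polyhedron with first Betti number zero.
\end{corollary}
\begin{proof}
Here $\overline B=Z_1$, and $[\partial_1]$ is totally unimodular.
\end{proof}

\begin{corollary}
For every fixed $\Delta$, strictly $\Delta$-modular integer programs $\min\{w\cdot y:My\le b,\ y\in\Z^n\}$ are solvable in deterministic polynomial time.
\end{corollary}
\begin{proof}
Let $M_0$ be a nonsingular $n\times n$ submatrix of $M$. Then $MM_0^{-1}$ is totally unimodular, and $M\Z^n$ has index $\Delta$ in the regular lattice $MM_0^{-1}\Z^n$. Apply Theorem~\ref{thm:coset} to the slack vector $b-My$.
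\end{proof}

\begin{remark}
Neither hypothesis of Theorem~\ref{thm:main} can be dropped unless $\mathrm P=\mathrm{NP}$. The hard instances of~\cite{DH} have torsion-free $H_p$. For the other hypothesis, start with a graph and take a wedge of circles, one for each edge. Attach discs that kill twice each circle and, for each vertex, the sum of the circles of its edges. Triangulate, giving each circle weight $1$ and all other edges a large weight. The group $H_1$ is finite, so the torsion is inherited. For the sum of all the circles, the optimum is the number of edges of the graph minus the size of a maximum cut.
\end{remark}

\section{Discussion}

The strongest statement one could hope for assumes only that all the groups $\Tor H_p(K,L_0)$ have bounded order, whether or not their torsion is inherited. We have not proved this. It would follow from the conjecture that integer programs with bounded maximal minors are solvable in polynomial time, which remains open; see~\cite{NNSZ,FGH}. Our proof needs regularity in order to use Seymour's theorem.

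The exponent of our running time grows very quickly with $m$, because of Ramsey's theorem, the directed grid theorem and the induction in Proposition~\ref{prop:cover}. The algorithm is therefore not practical. Can the constant $\kappa$ be taken polynomial in $m$? Is there an algorithm whose exponent does not depend on $m$, even in the setting of Corollary~\ref{cor:h1}?

\end{document}
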